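\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
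\newcommand{\bk}{\mathbf k}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\hp}{\tfrac\pi2}

\title{Long-time dynamics for the Einstein-Klein-Gordon equations\\
close to anti-de Sitter space with Robin boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherically symmetric Einstein-Klein-Gordon system with conformal mass near four-dimensional anti-de Sitter space, with a reflecting Robin condition at infinity. In the Dirichlet and Neumann cases the linear spectrum is completely resonant, and anti-de Sitter space is expected to be unstable. The physics literature predicts that stability is restored once the resonances are removed. We prove this prediction on every polynomial time scale. For almost every Robin parameter below the threshold of linear stability and for every $N$, smooth perturbations of small size $\eps$ remain of size $\eps$ up to time $\eps^{-N}$, and no trapped sphere forms during that time. The proof compares the solution with a quasi-periodic approximation given by a Birkhoff normal form. The difference is controlled in a weak norm by the Hamiltonian structure, and in a strong norm by a uniform bound on the blueshift of radial light rays.
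\end{abstract}

{\small\noindent\textit{Keywords:} anti-de Sitter space, Einstein-Klein-Gordon equations, almost global existence, Birkhoff normal form.}

{\small\tableofcontents}

\section{Presentation of the problem and main result}

Anti-de Sitter space (AdS) is the simplest solution of the Einstein equations with negative cosmological constant. Light reaches its conformal boundary in finite time, so the evolution requires a boundary condition. A reflecting condition confines waves as in a box. Small perturbations then do not disperse, and their fate depends on the resonances between the linear frequencies. For a scalar field of conformal mass there is a one-parameter family of reflecting conditions, of Robin type. This work shows that the Robin parameter prevents gravitational collapse for very long times.

\medskip

In suitable units, the equations are
$$
\mathrm{Ric}-\tfrac12R\,\mathbf g-3\mathbf g=2\,\dd\phi\otimes\dd\phi-\big(|\nabla\phi|^2-2\phi^2\big)\mathbf g,\qquad \Box_{\mathbf g}\phi+2\phi=0 .
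$$
We consider spherically symmetric solutions, written as
$$
\mathbf g=\frac{-Ae^{-2\delta}\dd t^2+A^{-1}\dd x^2+\sin^2x\;\mathbf g_{\mathbb S^2}}{\cos^2x},\qquad A=1-\fm\,\frac{\cos^3x}{\sin x},\qquad x\in[0,\hp).
$$
AdS corresponds to $\phi=\fm=\delta=0$. Dots and primes stand for $\partial_t$ and $\partial_x$. With $r\triangleq\tan x$ and $c\triangleq Ae^{-\delta}$, the equations reduce to (see \cite{BR,BHM})
\begin{equation}\label{EKG}
\left\{\begin{aligned}
&\dot\phi=c\,\Pi, &&\dot\Pi=r^{-2}(r^2c\,\phi')'+\frac{2e^{-\delta}\phi}{\cos^2x},\\
&\delta'=-\sin x\cos x\,(\phi'^2+\Pi^2),\qquad &&\fm'=r^2\Big(A(\phi'^2+\Pi^2)-\frac{2\phi^2}{\cos^2x}\Big).
\end{aligned}\right.
\end{equation}
The centre is regular, $\fm(t,0)=0$, and time is normalized at infinity, $\delta(t,\hp)=0$. We use the unknown $U=(w,p)\triangleq(r\phi,r\Pi)$ and impose
\begin{equation}\label{robin}
w'(t,\hp)=b\,w(t,\hp),\qquad b\in\R .
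\end{equation}
Thus $b=0$ is the Neumann condition, and $b=-\infty$ is formally the Dirichlet one.

The second line of \eqref{EKG} can be integrated explicitly. Set
\begin{equation}\label{coeff}
\begin{gathered}
g\triangleq w'-w\cot x,\qquad E\triangleq p^2\cos^2x+(g\cos x-w\sin x)^2,\qquad \delta=\int_x^{\pi/2}E(y)\cot y\,\dd y,\\
\mu\triangleq e^{\delta}\int_0^xe^{-\delta}\big(p^2+g^2+w^2+w^2E\big)\dd y,\qquad a\triangleq\mu\cot x-w^2 .
\end{gathered}
\end{equation}
As we check in Section \ref{sec:ham}, one has $A=1-a\cos^2x$, and \eqref{EKG} becomes the quasi-linear nonlocal wave equation
\begin{equation}\label{main}
\dot U=X(U)\triangleq\big(c\,p,\ (c\,w')'-Vw\big),\qquad c=e^{-\delta}(1-a\cos^2x),\qquad V\triangleq e^{-\delta}\,\frac{a+2w^2}{\sin^2x}\cdot
\end{equation}
We solve it in the spaces of functions on $[0,\hp]$
\begin{align*}
\cW^0&\triangleq\big\{U\in W^{1,\infty}\times L^\infty\ :\ w(0)=0\big\},\\
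\cW^1&\triangleq\big\{U\in W^{2,\infty}\times W^{1,\infty}\ :\ w(0)=p(0)=0,\ w'(\hp)=bw(\hp)\big\}.
\end{align*}
A \emph{solution} is a bounded curve in $\cW^1$ which is Lipschitz in $\cW^0$ and satisfies \eqref{main} almost everywhere.

The linearization at $U=0$ is $\ddot w=w''$. It is stable exactly when $b<2/\pi$. In that case the $L^2$-normalized modes $e_n$ are proportional to $\sin(\omega_nx)$, where $\omega_n>0$ is defined by
\begin{equation}\label{freq}
\omega_n+\tfrac2\pi\arctan\big(b/\omega_n\big)=2n-1,\qquad n\geqslant1 .
\end{equation}
The complex amplitudes of $U$ are
$$
u_n\triangleq\tfrac1{\sqrt2}\int_0^{\pi/2}\big(\omega_n^{1/2}w+\ii\,\omega_n^{-1/2}p\big)e_n\,\dd x .
$$

Let us recall what is known. The admissible linear boundary conditions were classified by Ishibashi and Wald \cite{IW}. Local well-posedness of the nonlinear problem, with Robin conditions included, is due to Holzegel and Warnick \cite{HW}. Since the nonlinearity is cubic, the standard energy method gives a lifespan of order $\eps^{-2}$ for data of size $\eps$. Dafermos and Holzegel \cite{DH} conjectured that AdS is unstable under reflecting conditions. For a massless scalar field, Bizo\'n and Rostworowski \cite{BR} observed numerically that black holes form precisely on the time scale $\eps^{-2}$, and they traced this to the resonant spectrum. Moschidis \cite{Mos} proved instability for massless Vlasov matter, in a topology of low regularity.

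In the opposite direction, Dias, Horowitz, Marolf and Santos \cite{DHMS} argued by formal perturbation theory that a spectrum which is resonant only asymptotically should give nonlinear stability for sufficiently regular perturbations. The spectrum \eqref{freq} with $b\neq0$ is of this kind. Numerical evolutions support their picture, both in a spherical cavity \cite{MR} and for Robin conditions at infinity \cite{MW}; see also \cite{BHM}. To our knowledge, no rigorous stability result beyond the time $\eps^{-2}$ was available for general small data in \eqref{EKG}, under any reflecting boundary condition.

\medskip

We call a datum $U_0=(w_0,p_0)$ \emph{smooth} if $w_0$ and $p_0$ are restrictions to $[0,\hp]$ of odd $C^\infty$ functions. The equation determines the time derivatives at $t=0$ through
\begin{equation}\label{jets}
U^{(0)}\triangleq U_0,\qquad U^{(j+1)}\triangleq\frac{\dd^j}{\dd t^j}\Big|_{t=0}X\Big(\sum_{i\leqslant j}U^{(i)}\frac{t^i}{i!}\Big).
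\end{equation}
We call $U_0$ \emph{compatible} if every $U^{(j)}$ satisfies \eqref{robin}. This is necessary for the solution to be smooth up to the boundary. It holds automatically if $U_0$ vanishes near $x=\hp$. Our main result reads as follows.

\begin{theorem}[\textbf{Almost global stability of anti-de Sitter space}]\label{thm}
There is a set $\mathcal B\subset(-\infty,2/\pi)$ of measure zero with the following property. For every $b\in(-\infty,2/\pi)\setminus\mathcal B$ and every integer $N\geqslant1$, there exist $s\in\N$ and $\eps_0,C>0$ such that, if $0<\eps<\eps_0$ and $U_0$ is a smooth compatible datum with
$$
\|w_0\|_{C^s}+\|p_0\|_{C^s}\leqslant\eps,
$$
then \eqref{main} has a unique solution on $[-\eps^{-N},\eps^{-N}]$ with $U(0)=U_0$. On this interval,
\begin{gather}
\|U(t)\|_{\cW^1}\leqslant C\eps,\qquad \|A(t)-1\|_{L^\infty}+\|\delta(t)\|_{L^\infty}\leqslant C\eps^2,\label{thm1}\\
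\sum_{n\geqslant1}\omega_n^3\,\big||u_n(t)|^2-|u_n(0)|^2\big|\leqslant C\eps^{7/2}.\label{thm2}
\end{gather}
\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}
\item Since $\mathbf g(\nabla r,\nabla r)=A/\cos^2x$, the bound \eqref{thm1} excludes trapped and marginally trapped spheres. It also gives $|\phi|+|\phi'|+|\Pi|\lesssim\eps$ up to the centre, so the scalar curvature stays $O(\eps^2)$-close to that of AdS.
\item Estimate \eqref{thm2} rules out a transfer of energy between the modes. Such a transfer drives the collapse observed in \cite{BR}.
\item The threshold $2/\pi$ is that of linear stability. For $b=2/\pi$ the linearized equation has the solution $w=tx$, and for $b>2/\pi$ it has an exponentially growing one.
\item We do not prove stability for all times. We say nothing about the resonant cases $b=0$ and $b=-\infty$, or about perturbations without spherical symmetry. The data are small in $C^s$ with $s$ depending on $N$, while the solution is controlled in $\cW^1$.
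\end{enumerate}
\end{remark}

\paragraph{Ideas of the proof}
Our starting point is the mechanism found by Murgante, Roulley and Scrobogna \cite{MRS} for circular vortex sheets. There, a parameter already present in the model, the Weber number, moves the linear frequencies. For almost all of its values the non-trivial resonances disappear, and the Hamiltonian structure turns this into almost global stability for a quasi-linear problem that is otherwise unstable. Here the Robin parameter plays this role. The method goes back to \cite{BG} for semi-linear equations and to \cite{Delort,BD,BMM} for quasi-linear ones.

These quasi-linear works rely on paradifferential calculus on the circle. The boundary prevents us from doing the same. The nonlinearity does not preserve the domains of high powers of the linear operator, so the amplitudes $u_n$ of a smooth solution need not decay rapidly. We proceed instead in three steps.
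\begin{enumerate}
\item[\bf i] We build quasi-periodic approximate solutions $\bar U$ with $K\simeq\eps^{-\kappa}$ frequencies and an error $\eps^M$, where $M$ is arbitrary. We show that every smooth compatible datum is extremely close to one of them. Deducing long-time bounds from approximate quasi-periodic solutions is an idea of Bourgain \cite{Bourgain}. Frequency cut-offs depending on $\eps$ are used in \cite{BFG,BBGI}.
\item[\bf ii] We control $v=U-\bar U$ in the weak norm $\|v\|_0^2=\sum|u_n(v)|^2$. The high modes are treated with an almost invariant projector, in the spirit of adiabatic theory \cite{Nenciu}. Its construction only separates the high positive frequencies from all the others. The corresponding divisors are large, and they compensate for the derivative in the nonlinearity.
\item[\bf iii] We control $v$ in $\cW^1$ by integration along radial light rays. The frequencies of $\bar U$ do not resonate with the period of a bouncing ray, so the total blueshift of each ray stays bounded. The link between ray dynamics and energy growth is classical for strings with a moving end \cite{Cooper}.
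\end{enumerate}
On a time interval of length $T$, steps {\bf ii} and {\bf iii} give
$$
\sup\|v\|_0\lesssim T^3\big(\eps^{M/2}+\sup\|v\|_{\cW^1}^2\big),\qquad
\sup\|v\|_{\cW^1}\lesssim T^2\eps^{M/2}+T^{12}\sup\|v\|_0 .
$$
The powers of $T$ do not depend on $M$. The two inequalities therefore close for $T=\eps^{-N}$ as soon as $M\gg N$.

\subparagraph{Structure of the manuscript}
Section \ref{sec:2} contains the Hamiltonian formulation and the non-resonance conditions. The nonlinear estimates are gathered in Section \ref{sec:3}. In Section \ref{sec:4} we write the system along light rays and solve it locally in time. The approximate solutions are built in Section \ref{sec:5}, and the flow around them is reduced in Section \ref{sec:6}. Theorem \ref{thm} is proved in Section \ref{sec:7}.

\section{Hamiltonian structure and non-resonance conditions}\label{sec:2}

Throughout the paper $b<2/\pi$. We set
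\begin{align*}
\cH^{1/2}&\triangleq\{U\in H^1\times L^2:\ w(0)=0\},\\
\cH^{3/2}&\triangleq\{U\in H^2\times H^1:\ w(0)=p(0)=0,\ w'(\hp)=bw(\hp)\},
\end{align*}
and we denote the symplectic form by $\varpi(U_1,U_2)\triangleq\int_0^{\pi/2}(w_1p_2-p_1w_2)\,\dd x$.

\subsection{The Hamiltonian formulation}\label{sec:ham}

We first derive \eqref{coeff} and \eqref{main}. Let $q\triangleq r\phi'=w'-w/(\sin x\cos x)$, so that $q\cos x=g\cos x-w\sin x$. The second line of \eqref{EKG} reads
\begin{equation}\label{constr}
\delta'=-\frac{\cos^3x}{\sin x}(p^2+q^2)=-E\cot x,\qquad \fm'=A(p^2+q^2)-\frac{2w^2}{\cos^2x}\cdot
\end{equation}
Hence $(e^{-\delta}\fm)'=e^{-\delta}(p^2+q^2-2w^2/\cos^2x)$. Adding $(e^{-\delta}w^2\tan x)'$, we obtain $e^{-\delta}(p^2+g^2+w^2+w^2E)$. Therefore $\mu=\fm+w^2\tan x$ and $a=\fm\cot x$. Differentiating $A$ with the help of \eqref{constr}, we find
\begin{equation}\label{cprime}
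c'=e^{-\delta}\cot x\,\big((1+2\sin^2x)\,a+2w^2\big).
\end{equation}
Finally, the first line of \eqref{EKG} gives $\dot w=cp$ and
\begin{equation}\label{pdot}
\dot p=\frac{(c\,rq)'}{r}+\frac{2e^{-\delta}w}{\cos^2x}=(cw')'-\Big(\frac{c'}{\sin x\cos x}+\frac{2(c-e^{-\delta})}{\cos^2x}\Big)w .
\end{equation}
By \eqref{cprime}, the last bracket equals $V$.

It is classical that the total mass generates the spherically symmetric dynamics \cite{Unruh}. In our setting this takes the following form. The maps involved are analytic on $\cH^{3/2}$ by Lemma \ref{lem:maps} below.

\begin{proposition}\label{prop:ham}
Let $H(U)\triangleq\frac12\mu(\hp)-\frac b2w(\hp)^2$. Then $\dd H(U)[\hat U]=\varpi(X(U),\hat U)$ for all $U,\hat U\in\cH^{3/2}$. In particular,
\begin{equation}\label{sym}
\varpi\big(DX(U)U_1,U_2\big)=-\varpi\big(U_1,DX(U)U_2\big),\qquad U,U_1,U_2\in\cH^{3/2}.
\end{equation}
\end{proposition}

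\begin{proof}
A hat denotes the derivative in the direction $\hat U$. From \eqref{constr},
$$
\hat\fm'=\delta'\hat\fm+2A(p\hat p+q\hat q)-\frac{4w\hat w}{\cos^2x},\qquad \hat q=r(\hat w/r)'.
$$
We have $cq\hat q=(cq\hat w)'-r^{-1}(c\,rq)'\hat w$. Together with \eqref{pdot}, this gives
$$
\big(e^{-\delta}\hat\fm-2cq\hat w\big)'=2cp\,\hat p-2\big((cw')'-Vw\big)\hat w .
$$
The function differentiated on the left vanishes at $x=0$. Near $\hp$, both $e^{-\delta}$ and $c$ are $1+O(\cos^2x)$, and $\hat\fm=\hat\mu-2w\hat w\tan x$. So this function equals
$$
\hat\mu-2w'\hat w+2w\hat w\cot x+O(\cos x),
$$
which tends to $2\,\dd H(U)[\hat U]$ by \eqref{robin}. Integration gives the first claim. Identity \eqref{sym} is the symmetry of $\dd^2H(U)$.
\end{proof}

The system is also reversible. The first component of $X$ is odd in $p$, and the second is even in $p$.

\subsection{Analysis of the linearized system}

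The linear part of $X$ is $\cL_0U\triangleq(p,w'')$. The operator $-\partial_x^2$, with $w(0)=0$ and \eqref{robin}, is self-adjoint. It is positive because $b\,w(\hp)^2\leqslant\max(b,0)\frac\pi2\int w'^2$. Its eigenvalues $\omega_n^2$ are simple and given by \eqref{freq}, and $\omega_n\simeq n$. We define $\cH^\sigma$ by the norm
$$
\|U\|_\sigma^2\triangleq\sum_{n\geqslant1}\omega_n^{2\sigma}|u_n|^2 .
$$
For $\sigma=\frac12$ and $\sigma=\frac32$ we recover the two spaces above.

On the complexified spaces we use coordinates $(u_n^+,u_n^-)$, equal to $(u_n,\overline{u_n})$ for real $U$. Then $\cL_0$ is diagonal, with eigenvalues $-\ii\lambda_{(n,\pm)}$ where $\lambda_{(n,\pm)}\triangleq\pm\omega_n$. Moreover
\begin{equation}\label{varpi}
\varpi(U_1,U_2)=\ii\sum_{n\geqslant1}\big(u_{1,n}^+u_{2,n}^--u_{1,n}^-u_{2,n}^+\big).
\end{equation}
Agmon's inequality and H\"older's inequality give, for $v\in\cW^1$,
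\begin{equation}\label{interp}
\|v\|_{\cW^0}\lesssim\|v\|_{1/2}^{1/2}\|v\|_{3/2}^{1/2}\lesssim\|v\|_0^{1/3}\|v\|_{\cW^1}^{2/3}.
\end{equation}

\subsection{Non-resonance conditions}

\begin{proposition}\label{prop:nr}
There is a null set $\mathcal B\subset(-\infty,2/\pi)$ such that, for $b\notin\mathcal B$ and $L\in\N$, there exist $C,\tau>0$ with
\begin{equation}\label{nr}
\operatorname{dist}\Big(\sum_{n\leqslant K}\ell_n\omega_n,\ \Z\Big)\geqslant C^{-1}K^{-\tau}
\end{equation}
for all $K\geqslant1$ and all $\ell\in\Z^K$ such that $0<\sum|\ell_n|\leqslant L$.
\end{proposition}

As in \cite{DS,MRS}, we regard the mode numbers as continuous variables, and the non-degeneracy comes from a determinant of Vandermonde type. We use the following sublevel estimate \cite[Section 17]{Russmann}. If $\|\Phi\|_{C^{J+1}(I)}\leqslant C_0$ and $\max_{0\leqslant j\leqslant J}|\Phi^{(j)}|\geqslant c_0>0$ on a compact interval $I$, with $J\geqslant1$, then
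\begin{equation}\label{sublevel}
\big|\{b\in I:|\Phi(b)|\leqslant\eta\}\big|\leqslant C(I,J,c_0,C_0)\,\eta^{1/J}\qquad\text{for all }\eta>0 .
\end{equation}

\begin{proof}
\textbf{Step 1: analytic dependence.} Let $\Theta(\omega)\triangleq\omega+\frac2\pi\arctan(b/\omega)$ for $\omega>0$. If $b\leqslant0$, then $\Theta'\geqslant1$ and $\Theta(0^+)\leqslant0$. If $0<b<2/\pi$, then $\Theta$ is strictly convex, with $\Theta(0^+)=1$ and $\Theta'(0^+)<0$. In both cases, for every real $\nu\geqslant1$ the equation $\Theta(\omega)=\nu$ has exactly one positive root, and $\Theta'>0$ there.

Write this root as $\omega=\nu+\nu^{-1}G(\theta,b)$ with $\theta=\nu^{-2}$. Then
\begin{equation}\label{eqG}
G+\frac2\pi\,\frac b{1+\theta G}\,\Lambda\Big(\frac{\theta b^2}{(1+\theta G)^2}\Big)=0,\qquad\Lambda(\sigma)\triangleq\frac{\arctan\sqrt\sigma}{\sqrt\sigma},
\end{equation}
and $G\to-2b/\pi$ as $\theta\to0$. The derivative of the left-hand side with respect to $G$ is $\Theta'(\omega)>0$ if $\theta>0$, and it is $1$ if $\theta=0$. Hence $G$ is real analytic near $[0,1]\times(-\infty,2/\pi)$.

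\smallskip
\textbf{Step 2: expansion at $b=0$.} With $\Gamma=\theta G$ and $\xi=\theta b$, equation \eqref{eqG} becomes
$$
\Gamma(1+\Gamma)=-\tfrac2\pi\,\xi\,\Lambda\big(\xi b(1+\Gamma)^{-2}\big).
$$
So $\Gamma$ is a convergent power series in $(\xi,b)$, divisible by $\xi$. For $b=0$ it reduces to $\frac12(\sqrt{1-8\xi/\pi}-1)$, in which every positive power of $\xi$ has a non-zero coefficient. It follows that
\begin{equation}\label{degree}
G(\theta,b)=\sum_{j\geqslant1}G_j(\theta)\,b^j,\qquad\text{where $G_j$ is a polynomial of degree exactly $j-1$.}
\end{equation}

\textbf{Step 3: a compact family.} Denote by $G[\theta_1,\dots,\theta_j]$ the divided differences of $G$ in its first variable. They are continuous in the nodes, which may coincide. For $k\leqslant L$ consider the functions
\begin{equation}\label{family}
\Phi(b)=d_0+\sum_{j=1}^kd_j\,G[\theta_1,\dots,\theta_j](b),\qquad d\in\R^{k+1},\quad|d|=1,\quad\theta\in[0,1]^k .
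\end{equation}
None of them vanishes identically. Indeed $\Phi(0)=d_0$. By \eqref{degree}, the coefficient of $b^j$ in $\Phi$, for $1\leqslant j\leqslant k$, is a non-zero multiple of $d_j$ plus a combination of $d_1,\dots,d_{j-1}$.

The functions \eqref{family} are analytic on $(-\infty,2/\pi)$, so at each point one of their derivatives is non-zero. Fix a compact interval $I\subset(-\infty,2/\pi)$. By compactness in $(d,\theta,b)$, the hypotheses of \eqref{sublevel} hold on $I$ with the same $J,c_0,C_0$ for the whole family.

\smallskip
\textbf{Step 4: measure estimate.} Let $n_1,\dots,n_k\leqslant K$ be the support of $\ell$, let $\theta_i=(2n_i-1)^{-2}$, and let $\ell_0\in\Z$. By Newton's interpolation formula, $\ell_0+\sum\ell_n\omega_n$ has the form \eqref{family}, apart from the normalization of $d$, with
$$
|d|\geqslant|d_k|=\frac{|\ell_{n_k}|}{2n_k-1}\prod_{i<k}|\theta_k-\theta_i|\geqslant(2K)^{-4L}.
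$$
So the set of $b\in I$ for which $|\ell_0+\sum\ell_n\omega_n|\leqslant K^{-\tau}$ has measure $O(K^{(4L-\tau)/J})$. It is empty except for $O(K^{L+1})$ choices of $(\ell,\ell_0)$. For $\tau$ large, these bounds are summable in $K$.

By the Borel-Cantelli lemma, almost every $b\in I$ satisfies \eqref{nr} for large $K$. The remaining values of $K$ are covered by enlarging $C$, after discarding the countably many zeros of the functions $\ell_0+\sum\ell_n\omega_n$. We conclude by a countable union over $I$ and $L$.
\end{proof}

\section{Functional setting}\label{sec:3}

We need two more spaces:
$$
\cW^2\triangleq\cW^1\cap(W^{3,\infty}\times W^{2,\infty}),\qquad\widetilde\cW^1\triangleq\cW^0\cap(W^{2,\infty}\times W^{1,\infty}).
$$
The second one does not include the Robin condition. A map between Banach spaces is called \emph{entire} if it extends holomorphically to the complexified spaces and is bounded on bounded sets.

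\subsection{Estimates on the metric coefficients}

\begin{lemma}\label{lem:maps}
The following maps are entire:
\begin{enumerate}
\item[(i)] $X:\cH^{3/2}\to\cH^{1/2}$ and $H:\cH^{3/2}\to\R$;
\item[(ii)] $c:\cW^1\to W^{2,\infty}$, $Vw:\cW^1\to W^{1,\infty}$ and $X:\cW^2\to\widetilde\cW^1$.
\end{enumerate}
The maps $c-1$, $\delta$ and $a$ vanish to second order at $U=0$. The maps $Vw$ and $X-\cL_0$ vanish to third order. For $U\in\cW^1$ one has $c'(0)=c'(\hp)=0$ and $c(\hp)=1$.

Moreover, for every $j$ there is $s$ such that smooth data with $\|U_0\|_{C^s}\leqslant1$ have smooth derivatives \eqref{jets}, with $\|U^{(j)}\|_{C^3}\lesssim_j\|U_0\|_{C^s}$.
\end{lemma}

\begin{proof}
Let $\theta=\frac12$ in case (i) and $\theta=1$ in case (ii). Comparing $w'$ and $w\cot x$ with $w'(0)$, we see that $U\mapsto(w,p,g)$ is a bounded linear map into $x^\theta L^\infty$. The map $U\mapsto w'$ is bounded into $L^\infty$.

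The formulas \eqref{coeff} involve only products, integrals and exponentials of bounded functions. They define, in turn, entire maps with values
\begin{equation}\label{weights}
E\in x^{2\theta}L^\infty,\quad\delta\in L^\infty,\quad\delta'\in x^{2\theta-1}L^\infty,\quad\mu',\,a\in x^{2\theta}L^\infty,\quad\mu\in x^{2\theta+1}L^\infty,\quad a'\in x^{2\theta-1}L^\infty .
\end{equation}
By \eqref{main} and \eqref{cprime}, $c'$ and $Vw$ are entire with values in $x^{2\theta-1}L^\infty$. If $\theta=1$, their derivatives are entire with values in $L^\infty$. This proves (i) and (ii). The orders of vanishing and the boundary values can be read from the same formulas.

Finally, let $w$ and $p$ be odd and smooth. Then $g$, $E$, $\delta$ and $a$ are even, $\mu$ is odd, and $g,E,a=O(x^2)$. Every division by $\sin x$ in \eqref{coeff} and \eqref{main} acts on a function vanishing at $0$, and costs one derivative. So $X$ preserves oddness and is entire from odd $C^{k+k_0}$ pairs to odd $C^k$ pairs, for a fixed $k_0$ and every $k$. The last claim follows by induction.
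\end{proof}

The next lemma shows that the coefficients depend on $U$ through a norm weaker than that of $\cW^1$.

\begin{lemma}\label{lem:diff}
Let $U,\bar U$ belong to a bounded subset of $\cW^1$, let $v=U-\bar U$, and denote by $\Delta f$ the difference $f(U)-f(\bar U)$. Then
\begin{align}
\|\Delta c\|_{C^1}+\|\Delta(Vw)\|_{L^\infty}&\lesssim\|v\|_{\cW^0},\label{diff0}\\
|\Delta c''(x)|+|\Delta(Vw)'(x)|&\lesssim x^{-1/2}\,\|v\|_{\cW^0}^{1/2}\|v\|_{\cW^1}^{1/2}.\label{diff1}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho(x)\triangleq\min(\|v\|_{\cW^0},x\|v\|_{\cW^1})$. This function is non-decreasing, and $x\|v\|_{\cW^0}\lesssim\rho(x)$. We have
$$
|\Delta p|+|\Delta g|\lesssim\rho,\qquad|\Delta w|\lesssim x\|v\|_{\cW^0},\qquad|\Delta w'|\lesssim\|v\|_{\cW^0}.
$$
Using \eqref{weights} with $\theta=1$ for the other factors, we obtain in turn
$$
|\Delta E|\lesssim x\rho,\quad|\Delta\delta'|\lesssim\rho,\quad|\Delta\delta|\lesssim\|v\|_{\cW^0},\quad|\Delta\mu|\lesssim x^2\rho,\quad|\Delta\mu'|+|\Delta a|\lesssim x\rho,\quad|\Delta a'|\lesssim\rho .
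$$
Then \eqref{main} and \eqref{cprime} give $|\Delta c'|+|\Delta(Vw)|\lesssim\rho$ and $|\Delta c''|+|\Delta(Vw)'|\lesssim\rho/x$. Since $\Delta c(\hp)=0$ and $\rho\leqslant x^{1/2}\|v\|_{\cW^0}^{1/2}\|v\|_{\cW^1}^{1/2}$, both claims follow.
\end{proof}

\subsection{Polynomials in the low modes}

\begin{notation}\label{not}
From now on we fix $b\notin\mathcal B$ and $N\geqslant1$, and we set
$$
M\triangleq300N,\qquad T\triangleq\eps^{-N},\qquad K\triangleq\lfloor\eps^{-\kappa}\rfloor .
$$
We write $P\lesssim Q$ if $P\leqslant CQ$ with $C$ independent of $\eps$ and $K$. We write $P\lesssim_KQ$ if $P\leqslant CK^{C'}Q$, where the exponent $C'$ depends only on $b$ and $M$. Only finitely many such exponents occur below. We choose $\kappa>0$ so small that each of these factors $CK^{C'}$ is at most $\eps^{-1/2}$ for small $\eps$. The integer $s$ is chosen after $\kappa$, and $\eps_0$ is chosen last.
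\end{notation}

Let $z\in\C^K$, with Euclidean norm $|z|$. For $\bk=(\alpha,\beta)\in\N^K\times\N^K$ we write
$$
z^\bk\triangleq z^\alpha\bar z^\beta,\qquad|\bk|\triangleq|\alpha|+|\beta|,\qquad\Omega_\bk\triangleq\sum_{n\leqslant K}(\alpha_n-\beta_n)\omega_n .
$$
There are $\lesssim_K1$ indices with $|\bk|\leqslant M$, and they satisfy $|\Omega_\bk|\lesssim K$.

A Banach-valued function $f(z)$ is called \emph{admissible} if it extends holomorphically in $(z,\bar z)$, seen as independent variables, to a ball of radius $\gtrsim_K1$ on which $\|f\|\lesssim_K1$. Polynomials of bounded degree with coefficients $\lesssim_K1$ are admissible. So is the composition of an entire map with such a polynomial without constant term. By Cauchy's inequalities, the Taylor coefficients of degree at most $M$ of an admissible function are $\lesssim_K1$. If they all vanish, we write $f=O_{M+1}$. In that case
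\begin{equation}\label{cauchy}
\|f(z)\|\leqslant\eps^M,\qquad\|Df(z)\|\leqslant\eps^{M-1}\qquad\text{for }|z|\lesssim\eps .
\end{equation}

\section{Characteristic formulation of the system}\label{sec:4}

\subsection{Unfolding}

To $U\in\cW^0$ we associate $\varrho_\pm\triangleq p\pm\big(w'-bw(\hp)\big)$. We glue these two functions into a single function $\varrho=\varrho[U]$ on $\R$:
$$
\varrho(y)\triangleq\varrho_+(y)\ \text{ on }(0,\hp),\qquad\varrho(y)\triangleq\varrho_-(\pi-y)\ \text{ on }(\hp,\pi),\qquad\varrho(y+\pi)=-\varrho(y).
$$
Since $\int_0^{\pi/2}(\varrho_+-\varrho_-)\,\dd x=(2-b\pi)w(\hp)$ and $b\ne2/\pi$, we can recover $U$ from $\varrho$. The conditions $p(0)=0$ and \eqref{robin} express the continuity of $\varrho$ at $0$ and at $\hp$. Hence $U\mapsto\varrho[U]$ is an isomorphism from $\cW^0$ onto the bounded antiperiodic functions, and from $\cW^1$ onto the Lipschitz ones.

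We extend $c$ as an even $\pi$-periodic function of $y$. By Lemma \ref{lem:maps}, it belongs to $W^{2,\infty}(\R/\pi\Z)$ when $U\in\cW^1$. Using $c(\hp)=1$, one checks that
\begin{equation}\label{unfold}
\varrho[X(U)]=\partial_y(c\varrho)+F(U),\qquad F_\pm(U)\triangleq b\,w(\hp)\,c'-Vw\mp b\,p(\hp),
\end{equation}
where $F$ is obtained from $F_\pm$ by the same gluing. The function $F$ may jump on $\frac\pi2\Z$. For antiperiodic functions that are locally Lipschitz outside $\frac\pi2\Z$, we set
$$
\|\cG\|_*\triangleq\|\cG\|_{L^\infty}+\big\|\operatorname{dist}(y,\pi\Z)^{1/2}\,\partial_y\cG\big\|_{L^\infty(\R\setminus\frac\pi2\Z)} .
$$

\subsection{Estimates along light rays}

The radial light rays are the curves $\gamma(t,y)$ defined by $\dot\gamma=-c(t,\gamma)$ and $\gamma(0,y)=y$.

\begin{lemma}\label{lem:transport}
Let $T'>0$ and $c\in C^0([0,T'];C^1(\R/\pi\Z))$, with $\|c(t)-1\|_{W^{2,\infty}}\leqslant\frac12$. Assume that
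\begin{equation}\label{blue}
\Big|\int_0^t\partial_yc\big(t',\gamma(t',y)\big)\,\dd t'\Big|\leqslant1\qquad\text{for all }y\in\R,\ t\in[0,T'].
\end{equation}
Then the solution of $\partial_t\varrho=\partial_y(c\varrho)+\cG$ with $\varrho(0)=\varrho_0$ satisfies, on $[0,T']$,
\begin{align}
\|\varrho(t)\|_{L^\infty}&\lesssim\|\varrho_0\|_{L^\infty}+\int_0^t\|\cG\|_{L^\infty}\,\dd t',\label{tr0}\\
\|\varrho(t)\|_{W^{1,\infty}}&\lesssim(1+T')^2\Big(\|\varrho_0\|_{W^{1,\infty}}+\sup_{[0,T']}\|\cG\|_*\Big).\label{tr1}
\end{align}
\end{lemma}

\begin{proof}
Let $J\triangleq\partial_y\gamma=\exp\big(-\int_0^t\partial_yc(t',\gamma)\,\dd t'\big)$. By \eqref{blue}, $e^{-1}\leqslant J\leqslant e$. Consequently $|\partial_yJ|\lesssim T'$. The solution is given by
$$
J(t,y)\,\varrho\big(t,\gamma(t,y)\big)=\varrho_0(y)+\int_0^tJ(t',y)\,\cG\big(t',\gamma(t',y)\big)\,\dd t' .
$$
This proves \eqref{tr0}. To obtain \eqref{tr1}, it is enough to show that, for $0<y_2-y_1\leqslant1$,
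\begin{equation}\label{fubini}
\int_0^{T'}\big|\cG(t,\gamma(t,y_2))-\cG(t,\gamma(t,y_1))\big|\,\dd t\lesssim(1+T')(y_2-y_1)\sup\|\cG\|_* .
\end{equation}
Let $\mathsf n$ be the measure $\operatorname{dist}(y,\pi\Z)^{-1/2}\dd y$ plus a unit mass at each point of $\frac\pi2\Z$. The integrand in \eqref{fubini} is at most $2\|\cG\|_*\,\mathsf n(I_t)$, where $I_t\triangleq[\gamma(t,y_1),\gamma(t,y_2)]$.

This interval has length at most $e(y_2-y_1)$, and its endpoints move to the left with speed between $\frac12$ and $\frac32$. Each point of $\R$ therefore belongs to $I_t$ during a time at most $2e(y_2-y_1)$. The union of the intervals $I_t$ has $\mathsf n$-measure $\lesssim1+T'$. Fubini's theorem gives \eqref{fubini}.
\end{proof}

\subsection{Local existence}

\begin{proposition}\label{prop:lwp}
There are $\eta_0,t_*,C_*>0$ such that every $U_0\in\cW^1$ with $\|U_0\|_{\cW^1}\leqslant\eta_0$ generates a solution on $[0,t_*]$ with $\|U(t)\|_{\cW^1}\leqslant C_*\|U_0\|_{\cW^1}$. Solutions are uniquely determined by their initial datum.
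\end{proposition}

\begin{proof}
Let $\eta=\|U_0\|_{\cW^1}$. Starting from $U^0=0$, define $\varrho^{n+1}=\varrho[U^{n+1}]$ by
$$
\partial_t\varrho^{n+1}=\partial_y\big(c(U^n)\varrho^{n+1}\big)+F(U^n),\qquad\varrho^{n+1}(0)=\varrho[U_0].
$$
For $U$ small in $\cW^1$, Lemmas \ref{lem:maps} and \ref{lem:diff} give
$$
\|F(U)\|_{L^\infty}\lesssim\|U\|_{\cW^0},\qquad\|F(U)\|_*\lesssim\|U\|_{\cW^0}+\|U\|_{\cW^1}^3 .
$$
Condition \eqref{blue} is then automatic for $T'\leqslant1$. By \eqref{tr0} and \eqref{tr1}, the bounds $\|U^n\|_{\cW^0}\leqslant C_0\eta$ and $\|U^n\|_{\cW^1}\leqslant C_*\eta$ pass from $n$ to $n+1$ on $[0,t_*]$. For this we choose $C_0$ large, then $t_*$ small, then $C_*$ large, and finally $\eta_0$ small.

The difference $\varrho^{n+1}-\varrho^n$ solves the same transport equation, with source
$$
\partial_y\big((c(U^n)-c(U^{n-1}))\varrho^n\big)+F(U^n)-F(U^{n-1}).
$$
By \eqref{diff0}, this source is $O(\|U^n-U^{n-1}\|_{\cW^0})$ in $L^\infty$. So, after decreasing $t_*$, the sequence converges in $C^0([0,t_*];\cW^0)$. The limit is bounded in $\cW^1$ and solves \eqref{main}. The same $L^\infty$ estimate, on short time intervals, proves uniqueness.
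\end{proof}

\section{Birkhoff normal form and approximate solutions}\label{sec:5}

Let $\sP$ be the projector on the modes $n\leqslant K$. We identify its range with $\C^K$ through the amplitudes $u_n$. The inverse of this identification is
$$
\cU_1(z)\triangleq\frac1{\sqrt2}\sum_{n\leqslant K}\Big(\omega_n^{-1/2}(z_n+\bar z_n),\ -\ii\,\omega_n^{1/2}(z_n-\bar z_n)\Big)e_n,
\qquad\|\cU_1(z)\|_{\cW^1}\lesssim\sum_{n\leqslant K}n^{3/2}|z_n| .
$$

\subsection{Construction of the normal form}

\begin{proposition}\label{prop:nf}
There exist a real polynomial map $\cU:\C^K\to\cW^2$ and real polynomials $\tilde\omega_n$ in $|z_1|^2,\dots,|z_K|^2$, all of degree at most $M$ in $(z,\bar z)$ and with coefficients $\lesssim_K1$, such that the following holds. One has $\tilde\omega_n(0)=\omega_n$, the map $\cU-\cU_1$ vanishes to third order, and
$$
\sR\triangleq X(\cU)-\cD\,\cU=O_{M+1}\quad\text{in }\widetilde\cW^1,\qquad\text{where}\quad
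\cD\triangleq-\ii\sum_{n\leqslant K}\tilde\omega_n\big(z_n\partial_{z_n}-\bar z_n\partial_{\bar z_n}\big).
$$
\end{proposition}

\begin{proof}
We look for $\cU=\sum z^\bk\cU_\bk$, where $\cU_\bk=(w_\bk,\ii p_\bk)$ with $w_\bk,p_\bk$ real, and $\cU_{(\beta,\alpha)}=\overline{\cU_{(\alpha,\beta)}}$. We argue by induction on the degree. The linear part $\cU_1$ solves the problem in degree one.

Let $2\leqslant|\bk|\leqslant M$, with $\bk=(\alpha,\beta)$, and write $\Omega=\Omega_\bk$. Let $\mathbf 1_n$ be the $n$-th unit vector of $\Z^K$. Suppose first that $\alpha-\beta\neq\pm\mathbf 1_n$ for all $n\leqslant K$. The coefficient of $z^\bk$ in $\sR$ vanishes if
$$
(-\ii\Omega-\cL_0)\,\cU_\bk=(\ii f_1,f_2),
$$
where the right-hand side is determined by the terms of lower degree. By Lemma \ref{lem:maps}, its norm in $\widetilde\cW^1$ is $\lesssim_K1$, and it is zero if $|\bk|=2$. The functions $f_1,f_2$ are real, because the two components of $X$ are respectively odd and even in $p$. The equation is equivalent to
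\begin{equation}\label{homol}
p_\bk=-\Omega w_\bk-f_1,\qquad-w_\bk''-\Omega^2w_\bk=f_2+\Omega f_1,
\end{equation}
with the boundary conditions of $\cW^1$. The condition $p_\bk(0)=0$ follows from $f_1(0)=0$.

We have $|\Omega\pm\omega_m|\gtrsim_K1$ for all $m$. For $m\lesssim K$ this is \eqref{nr}, and for larger $m$ it follows from $|\Omega|\lesssim K$. So \eqref{homol} has a unique solution, with $\|w_\bk\|_{L^2}\lesssim_K1$. The equation itself then gives $\|\cU_\bk\|_{\cW^2}\lesssim_K1$.

Suppose now that $\alpha-\beta=\mathbf 1_n$, so that $\Omega=\omega_n$. There is one more unknown, namely the coefficient $\tilde\omega_{n,\beta}$ of $z^\beta\bar z^\beta$ in $\tilde\omega_n$. It adds $\tilde\omega_{n,\beta}(2\omega_n)^{-1/2}e_n$ to $f_1$ and $\tilde\omega_{n,\beta}(\omega_n/2)^{1/2}e_n$ to $f_2$. Exactly one real value of $\tilde\omega_{n,\beta}$ makes $f_2+\Omega f_1$ orthogonal to $e_n$. We then solve \eqref{homol} with $w_\bk\perp e_n$, with the same bounds as before.

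The equations for $(\alpha,\beta)$ and $(\beta,\alpha)$ are complex conjugate. This settles the case $\alpha-\beta=-\mathbf 1_n$ and shows that $\cU$ is real. Finally, $\sR$ is admissible by Lemma \ref{lem:maps}.
\end{proof}

The flow of $\cD$ is $\Psi^t(z)_n\triangleq e^{-\ii t\tilde\omega_n}z_n$, and it preserves each $|z_n|$. For $|z|\lesssim\eps$, we set
\begin{equation}\label{approx}
z(t)\triangleq\Psi^t(z),\qquad\bar U(t)\triangleq\cU(z(t)),\qquad\text{so that}\qquad\partial_t\bar U=X(\bar U)-\sR(z(t)).
\end{equation}
Note that $\|\bar U(t)\|_{\cW^2}\leqslant1$, and that $\|D\Psi^{t}(z)\|\lesssim T$ for $|t|\leqslant T$.

\subsection{Approximation of the initial datum}

The high modes of $\cU(z)$ are functions of the low ones. The next lemma shows that the compatibility conditions force the datum to obey the same relation, up to a very small error.

\begin{lemma}\label{lem:data}
If $s$ is large and $\eps$ is small, then for every $U_0$ as in Theorem \ref{thm} there is $z\in\C^K$ such that
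$$
\sum_{n\leqslant K}n^{3/2}|z_n|\lesssim\eps,\qquad\|U_0-\cU(z)\|_{\cW^1}\lesssim\eps^{M/2}.
$$
\end{lemma}

\begin{proof}
Fix an integer $\sigma\geqslant2(M+1)/\kappa$. By Lemma \ref{lem:maps} and compatibility, for $s$ large we have $U^{(j)}\in\cW^2$ and $\|U^{(j)}\|_{\cW^2}\lesssim\eps$ for all $j\leqslant\sigma$. For \emph{complex} $t$ with $|t|\leqslant1$, let
$$
\tilde U(t)\triangleq\sum_{j\leqslant\sigma}U^{(j)}\frac{t^j}{j!}\cdot
$$
By \eqref{jets} and Schwarz's lemma, $\|\partial_t\tilde U-X(\tilde U)\|_{1/2}\lesssim|t|^\sigma$.

The map $\sP\,\cU$ is the identity up to cubic terms with coefficients $\lesssim_K1$. It therefore has a holomorphic inverse on a ball of radius $\gtrsim_K1$ in the complexified space. Define $\zeta(t)=O(\eps)$ and $v(t)$ by
$$
\sP\,\cU(\zeta)=\sP\tilde U,\qquad v\triangleq\tilde U-\cU(\zeta).
$$
Then $v$ is holomorphic in $t$, with $\sP v=0$ and $\|v\|_{3/2}\lesssim1$. Writing $\cD\zeta$ for the vector field $\cD$ at the point $\zeta$, we have
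\begin{equation}\label{vdata}
\dot v=\cL_0v+\mathcal E-D\cU(\zeta)(\dot\zeta-\cD\zeta),
\end{equation}
where
$$
\mathcal E\triangleq\big(X(\tilde U)-X(\cU(\zeta))-\cL_0v\big)+\sR(\zeta)+\big(\partial_t\tilde U-X(\tilde U)\big),
\qquad\|\mathcal E\|_{1/2}\lesssim_K\eps\|v\|_{3/2}+\eps^{M+1}+|t|^\sigma .
$$
Applying $\sP$ to \eqref{vdata}, we get $|\dot\zeta-\cD\zeta|\lesssim\|\mathcal E\|_{1/2}$. Since $\|v\|_{3/2}=\|\cL_0v\|_{1/2}$, we can absorb the term $\eps\|v\|_{3/2}$ and obtain
$$
\|v\|_{3/2}\lesssim\|\dot v\|_{1/2}+\eps^{-1/2}\big(\eps^{M+1}+|t|^\sigma\big).
$$

For $0\leqslant j\leqslant\sigma$, let $m_j$ be the supremum of $\|v\|_{3/2}$ on the disc $|t|\leqslant jK^{-1/2}$. Since $\sP v=0$, we have $\|v\|_{1/2}\lesssim K^{-1}\|v\|_{3/2}$. Cauchy's inequality then gives $\|\dot v\|_{1/2}\lesssim K^{-1/2}m_{j+1}$ on the $j$-th disc. Since $K^{-\sigma/2}\lesssim\eps^{M+1}$, we arrive at
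$$
m_j\lesssim K^{-1/2}m_{j+1}+\eps^M,\qquad0\leqslant j<\sigma .
$$
Hence $\|v(0)\|_{3/2}=m_0\lesssim\eps^M$. We also have $\|v(0)\|_{\cW^2}\lesssim1$, so Agmon's inequality gives $\|v(0)\|_{\cW^1}\lesssim\eps^{M/2}$.

We take $z=\zeta(0)$, so that $|z-\sP U_0|\lesssim_K\eps^3$. Since $\cL_0U_0=U^{(1)}+O(\eps^3)$ in $\cH^{1/2}$, we have $\omega_n|u_n(U_0)|\leqslant|u_n(U^{(1)})|+C\eps^3$. By the Cauchy-Schwarz inequality,
$$
\sum_{n\leqslant K}n^{3/2}|z_n|\lesssim\|U^{(1)}\|_{3/2}+\eps^{5/2}\lesssim\eps .\qedhere
$$
\end{proof}

\section{Reduction of the flow around the approximate solutions}\label{sec:6}

\subsection{An almost invariant density for the light rays}

This is where we use the distance to the integers in \eqref{nr}.

\begin{lemma}\label{lem:density}
There is a real polynomial $\fd(z,\cdot)$, with coefficients $\lesssim_K1$ in $C^1(\R/\pi\Z)$ and with $\fd(0,\cdot)=1$, such that
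$$
\cD\fd-\partial_y\big(c(\cU(z))\,\fd\big)=O_{M+1}\qquad\text{in }C^0(\R/\pi\Z).
$$
\end{lemma}

\begin{proof}
The function $c(\cU(z))$ is admissible in $C^1(\R/\pi\Z)$ and equals $1$ at $z=0$. We construct the coefficients $\fd_\bk$, for $1\leqslant|\bk|\leqslant M$, by induction on the degree, and we require them to have zero mean. The equation for $\fd_\bk$ is
$$
-\ii\Omega_\bk\fd_\bk-\partial_y\fd_\bk=f_\bk .
$$
The function $f_\bk$ is a sum of derivatives of $C^1$ functions and of constant multiples of the coefficients $\fd_{\bk'}$ with $0<|\bk'|<|\bk|$. Thus it is continuous, it has zero mean, and $\|f_\bk\|_{C^0}\lesssim_K1$.

If $\alpha=\beta$, then $\Omega_\bk=0$, and we take the primitive of $-f_\bk$ with zero mean. If $\alpha\ne\beta$, then $|e^{\ii\pi\Omega_\bk}-1|\gtrsim_K1$ by \eqref{nr}. In this case there is a unique periodic solution. It is $\lesssim_K1$ in $C^1$, and it has zero mean because $\Omega_\bk\neq0$. The equations for $(\alpha,\beta)$ and $(\beta,\alpha)$ are conjugate, so $\fd$ is real.
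\end{proof}

\subsection{Block diagonalization}

Let $\cL(z)\triangleq DX(\cU(z))$. Let $\mathcal I_+\triangleq\{(n,+):n>K\}$, and let $\sP_+$ be the projector on the corresponding coordinates of the complexified space.

\begin{proposition}\label{prop:proj}
The operator $\cL(z)$ extends to a bounded map $\cH^{1/2}\to\cH^{-1/2}$, for which \eqref{sym} remains true. There is an operator-valued polynomial $\cP(z)$ with $\cP(0)=\sP_+$, whose coefficients have norm $\lesssim_K1$ on $\cH^0$ and on $\cH^{\pm1/2}$, such that
$$
\cD\cP-[\cL,\cP]=O_{M+1}\qquad\text{in the space of bounded operators }\cH^{1/2}\to\cH^{-1/2}.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: two classes of operators.} Let $\pi_k$ be the projector on the modes $2^k\leqslant n<2^{k+1}$, of both signs. For an operator $B$, let $|B|_{kl}$ be the norm of $\pi_kB\pi_l$ on $\cH^0$. We write
\begin{align*}
B\in\cA^0&\quad\text{if}\quad|B|_{kl}\lesssim_K2^{-\theta|k-l|}&&\text{for every }\theta<\tfrac32,\\
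B\in\cA^1&\quad\text{if}\quad|B|_{kl}\lesssim_K2^{(k+l)/2}\,2^{-\theta|k-l|}&&\text{for every }\theta<1 .
\end{align*}
The constants may depend on $\theta$, but the power of $K$ may not.

By Schur's test, the elements of $\cA^0$ are bounded on $\cH^0$ and $\cH^{\pm1/2}$, and those of $\cA^1$ map $\cH^{1/2}$ into $\cH^{-1/2}$. Summing over the intermediate index $m$, and using $2^{m/2}\leqslant2^{l/2}2^{|m-l|/2}$, we find
$$
\cA^0\subset\cA^1,\qquad\cA^0\cA^0\subset\cA^0,\qquad\cA^1\cA^0\subset\cA^1,\qquad\cA^0\cA^1\subset\cA^1 .
$$

By Lemma \ref{lem:maps}, $\cL(z)$ is admissible as an operator $\cH^{3/2}\to\cH^{1/2}$. Hence $|\cL(z)|_{kl}\lesssim_K2^{3l/2-k/2}$. By \eqref{sym} and \eqref{varpi}, the same bound holds with $k$ and $l$ exchanged. So $\cL(z)$ and its Taylor coefficients belong to $\cA^1$. This proves the first claim, and shows that $\cL$ is admissible as an operator $\cH^{1/2}\to\cH^{-1/2}$.

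\smallskip
\textbf{Step 2: the homological equation.} Let $B\in\cA^1$ and $|\bk|\leqslant M$. Define a matrix $S$ by
$$
S_{ij}\triangleq\frac{B_{ij}}{\ii(\lambda_i-\lambda_j-\Omega_\bk)}\quad\text{if exactly one of $i,j$ belongs to $\mathcal I_+$},\qquad S_{ij}\triangleq0\quad\text{otherwise}.
$$
We claim that $S\in\cA^0$. We treat the entries with $i\in\mathcal I_+$ and $j\notin\mathcal I_+$, the other case being symmetric. Let $C_1$ be a large constant, and let $i$ and $j$ lie in the dyadic blocks $k$ and $l$.

Suppose that $\max(2^k,2^l)\leqslant C_1K$. Write $i=(n,+)$, with $n>K$. The frequency $\omega_n$ does not occur in $\Omega_\bk$, and it can occur in $-\lambda_j$ only with a positive sign. So the divisor is a non-trivial integer combination of at most $M+2$ frequencies, and it is $\gtrsim_K1$ by \eqref{nr}. These blocks have dimension $O(K)$, so we can divide entry by entry at the cost of a power of $K$.

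Suppose that $\max(2^k,2^l)>C_1K$. We have $\lambda_i\gtrsim2^k$ and $\lambda_j\leqslant\omega_K$, and $-\lambda_j\gtrsim2^l$ when $2^l>K$. Therefore, on the block under consideration,
$$
\min\lambda_i-\max\lambda_j-|\Omega_\bk|\gtrsim2^k+2^l .
$$
On this block, $S=-\ii\int_0^\infty e^{t\Omega_\bk}e^{-t\lambda}Be^{t\lambda}\,\dd t$, where $\lambda$ is the diagonal operator with entries $\lambda_i$. So its norm is $\lesssim|B|_{kl}/(2^k+2^l)$. Since $2^{(k+l)/2}/(2^k+2^l)\leqslant2^{-|k-l|/2}$, the claim follows.

\smallskip
\textbf{Step 3: conjugation.} We construct polynomials
$$
\cT=\mathrm{Id}+\sum_{1\leqslant|\bk|\leqslant M}z^\bk\cT_\bk,\qquad\mathcal Z=\cL_0+\sum_{1\leqslant|\bk|\leqslant M}z^\bk\mathcal Z_\bk,
$$
with $\cT_\bk\in\cA^0$, $\mathcal Z_\bk\in\cA^1$ and $[\mathcal Z_\bk,\sP_+]=0$, such that $\cD\cT=\cL\cT-\cT\mathcal Z$ up to degree $M$. The coefficient of $z^\bk$ in this identity is
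$$
-\ii\Omega_\bk\cT_\bk-[\cL_0,\cT_\bk]+\mathcal Z_\bk=B_\bk .
$$
Here $B_\bk$ is a sum of products $\cL_{\bk'}\cT_{\bk''}$ and $\cT_{\bk''}\mathcal Z_{\bk'}$, and of scalar multiples of $\cT_{\bk''}$. All the coefficients of $\cT$ and $\mathcal Z$ in this sum have degree less than $|\bk|$. By Step 1 and induction, $B_\bk\in\cA^1$. We take for $\mathcal Z_\bk$ the block-diagonal part of $B_\bk$ with respect to $\sP_+$, and for $\cT_\bk$ the operator given by Step 2.

The formal power series $\cT\sP_+\cT^{-1}$ has coefficients in $\cA^0$. Since $\mathcal Z$ commutes with $\sP_+$, it satisfies $\cD(\cT\sP_+\cT^{-1})=[\cL,\cT\sP_+\cT^{-1}]$ up to degree $M$. We let $\cP$ be its truncation at degree $M$.
\end{proof}

\section{Energy estimates and proof of the main theorem}\label{sec:7}

Let $U_0$ be as in Theorem \ref{thm}. Let $z$ be given by Lemma \ref{lem:data}, and $\bar U$ by \eqref{approx}. Since $|z_n(t)|$ is constant, we have for all $t$
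\begin{equation}\label{Ubar}
\|\cU_1(z(t))\|_{\cW^1}\lesssim\eps,\qquad\|\bar U(t)-\cU_1(z(t))\|_{\cW^1}\lesssim\eps^{5/2}.
\end{equation}
Fix $\eta_1>0$ so small that $\|c(U)-1\|_{W^{2,\infty}}\leqslant\frac12$ whenever $\|U\|_{\cW^1}\leqslant\eta_1$. Let $U$ be a solution on $[0,T']$, with $T'\leqslant T$ and $U(0)=U_0$, and let $v\triangleq U-\bar U$. We make the bootstrap assumption
\begin{equation}\label{boot}
\|U(t)\|_{\cW^1}\leqslant\eta_1,\qquad\|v(t)\|_{\cW^0}\leqslant\eps^{M/3}\qquad\text{on }[0,T'],
\end{equation}
and we set
$$
\mathsf a\triangleq\sup_{[0,T']}\|v\|_0,\qquad\mathsf b\triangleq\sup_{[0,T']}\|v\|_{\cW^1}.
$$
Note that $\mathsf a\lesssim\mathsf b\lesssim1$, and that $\|v(0)\|_{\cW^1}\lesssim\eps^{M/2}$.

\subsection{Estimate of the strong norm}

\begin{lemma}\label{lem:strong}
Under \eqref{boot}, one has $\mathsf b\lesssim T^2\eps^{M/2}+T^{12}\mathsf a$.
\end{lemma}

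\begin{proof}
Let $c=c(U)$ and $\bar c=c(\bar U)$. We first check \eqref{blue} for the rays of $c$. By Lemma \ref{lem:density}, $\|\fd(z(t),\cdot)-1\|_{C^1}\lesssim\eps^{1/2}$. By the same lemma and \eqref{cauchy}, along a ray we have
$$
\frac{\dd}{\dd t}\log\fd\big(z(t),\gamma(t,y)\big)=\frac{\cD\fd-c\,\partial_y\fd}{\fd}=\partial_yc+O\big(\|c-\bar c\|_{C^1}+\eps^M\big).
$$
By \eqref{diff0} and \eqref{boot}, the error is $O(\eps^{M/3})$. Integrating in time, we see that the left-hand side of \eqref{blue} is $O(\eps^{1/2}+T\eps^{M/3})$, hence at most $1$.

By \eqref{unfold} and \eqref{approx}, the function $\varrho[v]$ solves $\partial_t\varrho[v]=\partial_y(c\,\varrho[v])+\cG$, where
$$
\cG\triangleq\partial_y\big((c-\bar c)\varrho[\bar U]\big)+F(U)-F(\bar U)+\varrho[\sR(z(t))].
$$
We now use Lemma \ref{lem:diff}, the bound $\|\bar U\|_{\cW^2}\leqslant1$, and \eqref{cauchy} for $\sR$ in $\widetilde\cW^1$. Together with \eqref{interp}, they give
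$$
\|\cG\|_*\lesssim\|v\|_{\cW^0}^{1/2}\|v\|_{\cW^1}^{1/2}+\eps^M\lesssim\mathsf a^{1/6}\mathsf b^{5/6}+\eps^M .
$$
So \eqref{tr1} yields $\mathsf b\lesssim T^2(\eps^{M/2}+\mathsf a^{1/6}\mathsf b^{5/6})$. We conclude by Young's inequality.
\end{proof}

\subsection{Estimate of the weak norm}

\begin{lemma}\label{lem:weak}
Under \eqref{boot}, one has $\mathsf a\lesssim T^3(\eps^{M/2}+\mathsf b^2)$.
\end{lemma}

\begin{proof}
By Taylor's formula and Lemma \ref{lem:maps}(i),
\begin{equation}\label{veq}
\dot v=\cL(z(t))\,v+\mathcal N,\qquad\|\mathcal N\|_{1/2}\lesssim\mathsf b^2+\eps^M .
\end{equation}
The curve $v$ is bounded in $\cH^{3/2}$ and Lipschitz in $\cH^{1/2}$, which justifies the computations below.

\smallskip
$\blacktriangleright$ \textit{High modes.} Let $Q(t)\triangleq\operatorname{Im}\varpi\big(\cP(z(t))v,v\big)$. By \eqref{varpi} and Proposition \ref{prop:proj},
$$
\big|Q-\|(\mathrm{Id}-\sP)v\|_0^2\big|\lesssim\eps^{1/2}\|v\|_0^2 .
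$$
By the Hamiltonian identity \eqref{sym}, $\varpi(\cP v,\cL v)=-\varpi(\cL\cP v,v)$. Therefore
$$
\dot Q=\operatorname{Im}\Big(\varpi\big((\cD\cP-[\cL,\cP])v,v\big)+\varpi(\cP\mathcal N,v)+\varpi(\cP v,\mathcal N)\Big).
$$
The first term is $O(\eps^M\|v\|_{1/2}^2)$ by Proposition \ref{prop:proj} and \eqref{cauchy}. The other two are $O(\|\mathcal N\|_0\|v\|_0)$. Integrating, we get
\begin{equation}\label{high}
\|(\mathrm{Id}-\sP)v(t)\|_0^2\lesssim T\eps^M+T(\mathsf b^2+\eps^M)\,\mathsf a+\eps^{1/2}\mathsf a^2 .
\end{equation}

$\blacktriangleright$ \textit{Low modes.} For $\zeta\in\C^K$, let $W(t)\triangleq D\cU(z(t))\,D\Psi^t(z)\zeta$. Differentiating \eqref{approx} with respect to $z$, we find
$$
\dot W=\cL(z(t))\,W-D\sR(z(t))\,D\Psi^t(z)\zeta .
$$
We have $\|D\cU(z(t))\zeta-\cU_1(\zeta)\|_0\leqslant\eps|\zeta|$. In particular $\|W(0)\|_0\lesssim|\zeta|$ and $\|W(t)\|_0\lesssim T|\zeta|$. By \eqref{sym}, the terms containing $\cL$ cancel in the derivative of $\varpi(v,W)$. Using \eqref{veq} and \eqref{cauchy}, we obtain
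$$
|\varpi(v(t),W(t))|\lesssim\big(\eps^{M/2}+T^2(\mathsf b^2+\eps^{M-1})\big)|\zeta| .
$$
Given $t$ and $\zeta'$ with $|\zeta'|\leqslant1$, we apply this with $\zeta=D\Psi^{-t}(z(t))\zeta'$. Then $|\zeta|\lesssim T$ and $W(t)=D\cU(z(t))\zeta'$. The supremum of $|\varpi(v,\cU_1(\zeta'))|$ over $|\zeta'|\leqslant1$ equals $2\|\sP v\|_0$. Hence
\begin{equation}\label{low}
\|\sP v(t)\|_0\lesssim T^3\big(\eps^{M/2}+\mathsf b^2\big)+\eps\,\mathsf a .
\end{equation}
We add \eqref{high} to the square of \eqref{low} and absorb the terms containing $\mathsf a$. This gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Recall that $M=300N$ and $T=\eps^{-N}$. Under \eqref{boot} we have $\mathsf a\lesssim\eps^{100N}$. Lemma \ref{lem:strong} gives $\mathsf b\lesssim\eps^{88N}$. Lemma \ref{lem:weak} then gives $\mathsf a\lesssim\eps^{147N}$, and a second application of Lemma \ref{lem:strong} gives $\mathsf b\lesssim\eps^{135N}$. Together with \eqref{Ubar}, this shows that \eqref{boot} implies
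\begin{equation}\label{improved}
\|v(t)\|_{\cW^1}\lesssim\eps^{135N},\qquad\|U(t)\|_{\cW^1}\lesssim\eps\qquad\text{on }[0,T'],
\end{equation}
with constants independent of $T'$. The bounds \eqref{improved} also hold at $t=0$.

Suppose that \eqref{improved} holds up to a time $T'<T$. By Proposition \ref{prop:lwp}, the solution extends to $[0,T'+t_*]$ and remains $O(\eps)$ in $\cW^1$. By the equations, $v$ is Lipschitz in $\cW^0$ there, with a constant independent of $T'$. So \eqref{boot} holds on a longer interval, and the gain in length depends only on $\eps$. After finitely many steps we reach the time $T$. Negative times follow by reversibility, and uniqueness is part of Proposition \ref{prop:lwp}.

The bounds \eqref{thm1} follow from \eqref{improved} and Lemma \ref{lem:maps}. Finally, by \eqref{Ubar} and \eqref{improved}, we have $\|U(t)-\cU_1(z(t))\|_{3/2}\lesssim\eps^{5/2}$. Setting $z_n=0$ for $n>K$, the Cauchy-Schwarz inequality gives
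$$
\sum_{n\geqslant1}\omega_n^3\,\big||u_n(t)|^2-|z_n|^2\big|\lesssim\eps^{7/2},\qquad|t|\leqslant T .
$$
Applying this at times $t$ and $0$ proves \eqref{thm2}.\qed

\end{document}
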